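\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Arm}{\operatorname{Arm}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Universality of crossing probabilities for the nodal sets of random polynomials and power series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the planar Bargmann--Fock series and the Kostlan polynomials in two variables with independent centered coefficients of unit variance and bounded fourth moment, for instance random signs. We prove that every macroscopic or mesoscopic crossing probability differs from its Gaussian value by at most a negative power of the scale. It follows that the nodal domains and the nodal lines of both models satisfy Russo--Seymour--Welsh estimates, that all nodal domains of the non-Gaussian Bargmann--Fock series are bounded, and that its critical level is zero. No symmetry or density is required of the coefficients. We first enclose the field between two fields built from weighted block sums of the coefficients. We then compare these sums with Gaussian vectors in Hellinger distance, along an exploration which reads each block with small probability.
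\end{abstract}

\maketitle

\section{Introduction}

Bogomolny and Schmit \cite{BS} predicted that the nodal domains of random waves resemble the clusters of critical percolation. For Gaussian fields with positive and rapidly decaying correlations, a large part of this picture is now established, see the survey \cite{Bel}. The central examples come from real algebraic geometry. They are the Kostlan polynomials
\begin{equation}\label{kostlan}
p_d(x)=\sum_{i+j\le d}\xi_{ij}\sqrt{\frac{d!}{i!\,j!\,(d-i-j)!}}\;x_1^ix_2^j,\qquad x\in\R^2,
\end{equation}
and their local limit, the Bargmann--Fock field
\begin{equation}\label{BF}
\mathbf f(x)=e^{-|x|^2/2}\sum_{i,j\ge0}\xi_{ij}\frac{x_1^ix_2^j}{\sqrt{i!\,j!}},\qquad x\in\R^2 .
\end{equation}

Suppose first that the $\xi_{ij}$ are independent standard Gaussian variables. A theorem of Alexander \cite{Ale} implies that the nodal lines of $\mathbf f$ are bounded. Beffara and Gayet \cite{BG} proved the Russo--Seymour--Welsh (RSW) estimates: a large rectangle of fixed shape is crossed by a nodal domain, and by a nodal line, with probability bounded away from $0$ and $1$. Beliaev, Muirhead and Wigman \cite{BMW} extended these estimates to the algebraic curves $\{p_d=0\}$. Rivera and Vanneuville \cite{RV} showed that $\{\mathbf f\ge-\ell\}$ has an unbounded component exactly when $\ell>0$, see also \cite{MV}.

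Among the open problems of \cite[Section 6]{Bel}, Beliaev asks whether the nodal domains of \eqref{BF} still behave like critical percolation when the coefficients are independent but not Gaussian. The proofs quoted above use the invariance of the law under isometries and under a change of sign, as well as Pitt's correlation inequality \cite{Pitt}. None of these tools is available for general coefficients. The universality theorems for zeros of such series, for instance \cite{TV} and \cite{FK} in one variable, concern local statistics and zero counts. A crossing event at scale $R$ is of a different nature, since it depends on about $R^2$ unit squares and can be changed by a modification in one of them. The closest non-Gaussian results are those of Lachi\`eze-Rey and Muirhead on stationary shot noise fields. They treat symmetric fields in \cite{LM1}, and in \cite{LM2} they use a Gaussian coupling to locate the critical level at high intensity.

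In this work we prove that the crossing probabilities do not depend asymptotically on the law of the coefficients. If these are independent and centered, with unit variance and bounded fourth moment, then for every quad $\mathcal Q$
\[
\big|\Pp(\{\mathbf f>0\}\text{ crosses }R\mathcal Q)-\Pp(\{\mathbf g>0\}\text{ crosses }R\mathcal Q)\big|\le CR^{-c},
\]
where $\mathbf g$ is the Gaussian field. The same holds for nodal lines, for joint laws of crossing events, and for the polynomials \eqref{kostlan} with $R=\sqrt d$. Thus the question of \cite{Bel} has the same answer as in the Gaussian case, as far as crossing probabilities are concerned. In particular the RSW estimates, the boundedness of the nodal domains and the phase transition at level zero hold for all these coefficients. To our knowledge these statements are new even for random signs.

The proof rests on a central limit theorem hidden in the series. The value of $\mathbf f$ at a typical point at distance $R$ from the origin involves about $R^2$ coefficients, with slowly varying weights. Up to a negligible error, $\mathbf f$ is therefore a local linear function of weighted sums of the coefficients over blocks of indices. After a slight smoothing, the sums over a block of size $N$ are at squared Hellinger distance about $1/N$ from a Gaussian vector. The total of these errors does not tend to zero, but it can be made smaller than any given positive power of $R$. On the other hand, a crossing event can be decided by an exploration which reads each block with polynomially small probability, and only the blocks that are read contribute to the error.

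The last step is a variant of the entropic bound of Dewan and Muirhead \cite{DM}. Explorations with small revealment go back to \cite{BKS,SS}. They were used for Gaussian fields in \cite{MV,GV}, and we also borrow from \cite{MV} the use of Cameron--Martin shifts to absorb small errors.

Section \ref{s:frame} contains the precise statements and the Gaussian results that we use. In Section \ref{s:approx} we construct the approximation by block sums, and in Section \ref{s:rate} we estimate the resulting errors on crossing events. The theorems are deduced in Sections \ref{s:main} and \ref{s:cor}. The two general inequalities on the Hellinger distance are proved in Appendices \ref{a:clt} and \ref{a:explo}.

\section{Framework and main results}\label{s:frame}

\subsection{The two models}

We write $\N=\{0,1,\dots\}$, and $|\alpha|=\alpha_1+\alpha_2$ for $\alpha\in\N^2$. For real vectors, $|\cdot|$ is the Euclidean norm and $|\cdot|_\infty$ is the supremum norm. Both models depend on a scale $R\ge2$ and are described by a family of functions $(\varphi_\alpha)_{\alpha\in I}$ on $\R^2$.

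In the \emph{Bargmann--Fock model}, $I=\N^2$ and
\[
\varphi_\alpha(x)=e^{-R^2|x|^2/2}\,\frac{(Rx)^\alpha}{\sqrt{\alpha!}} .
\]
In the \emph{Kostlan model}, $R=\sqrt d$, $I=\{\alpha:|\alpha|\le d\}$ and
\[
\varphi_\alpha(x)=(1+|x|^2)^{-d/2}\sqrt{\frac{d!}{\alpha!\,(d-|\alpha|)!}}\;x^\alpha .
\]
For a real array $a=(a_\alpha)_{\alpha\in I}$ we set
\[
f_a=\sum_{\alpha\in I}a_\alpha\varphi_\alpha,\qquad \|a\|_*=\sum_{\alpha\in I}\frac{|a_\alpha|}{(1+|\alpha|)^3}.
\]
The series converges locally uniformly when $\|a\|_*<\infty$.

\begin{hyp}\label{H}
The random variables $(\xi_\alpha)_{\alpha\in I}$ are independent and satisfy $\E\xi_\alpha=0$, $\E\xi_\alpha^2=1$ and $\E\xi_\alpha^4\le M$, where $M\ge3$ is a constant.
\end{hyp}

Under this hypothesis $\E\|\xi\|_*$ is bounded by an absolute constant. We put $f=f_\xi$ and $g=f_G$, where $G$ is an array of independent standard Gaussian variables. In the first model $f(x)=\mathbf f(Rx)$. In the second model $f$ has the same sign and the same zeros as $p_d$.

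\subsection{Connection events}

Fix $L\ge1$ and let $K_0=[-L,L]^2$ and $K=[-L-1,L+1]^2$.

\begin{definition}
Let $D,S,T$ be nonempty compact subsets of $K_0$, let $s\in\{-1,1\}$ and let $\ell\ge0$. The associated \emph{connection event} is the set of $\psi\in C(K)$ such that some connected component of $D\cap\{s\psi\ge\ell\}$ meets both $S$ and $T$. Its \emph{span} is the distance between $S$ and $T$ for the norm $|\cdot|_\infty$.
\end{definition}

A connection event is increasing if $s=1$ and decreasing if $s=-1$. It is closed in $C(K)$, hence measurable, because a Hausdorff limit of continua is a continuum. We denote by $\TV$ the total variation distance between the laws of two random variables. Our main result holds in both models.

\begin{theorem}\label{t:main}
There exists $c>0$, depending only on $L$, with the following property. For every $\kappa\in(0,1]$ and $M\ge3$ there is a constant $C$ such that, under Hypothesis \ref{H}, for all $R\ge2$ and all connection events $E_1,\dots,E_k$ of span at least $R^{\kappa-1}$,
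\[
\TV\Big(\big(\one_{E_j}(f)\big)_{j\le k},\ \big(\one_{E_j}(g)\big)_{j\le k}\Big)\le C\,k\,R^{-c\kappa}.
\]
\end{theorem}

The correlation length of $f$ is of order $1/R$. The theorem therefore covers all scales which exceed it by a power of $R$.

A \emph{quad} $\mathcal Q\subset\R^2$ is a homeomorphic image of $[0,1]^2$, with its four sides marked. A set $A$ \emph{crosses} $\mathcal Q$ if a connected component of $A\cap\mathcal Q$ meets the left and the right sides.

\begin{theorem}\label{t:rsw}
Assume Hypothesis \ref{H}, in either model, and let $\mathcal Q$ be a quad. There exist $c,C>0$ such that the probability that $\{f>0\}$ crosses $\mathcal Q$ differs by at most $CR^{-c}$ from the same probability for $g$. The same is true for $\{f<0\}$ and for $\{f=0\}$. If $\mathcal Q$ is a rectangle, then there is $c_{\mathcal Q}>0$ such that these three probabilities belong to $[c_{\mathcal Q},1-c_{\mathcal Q}]$ for all large $R$.
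\end{theorem}

For example, if the $\xi_{ij}$ in \eqref{kostlan} are random signs, then the real curve $\{p_d=0\}$ crosses any given rectangle of the plane with probability bounded away from $0$ and $1$ as $d\to\infty$.

\begin{theorem}\label{t:phase}
Let $\mathbf f$ be the series \eqref{BF} with coefficients satisfying Hypothesis \ref{H}.
\begin{enumerate}
\item There exist $c,C>0$ such that, for all $R\ge4$, the probability that a component of $\{\mathbf f\ge0\}$ or of $\{\mathbf f\le0\}$ meets both $[-\sqrt R,\sqrt R]^2$ and $\partial[-R,R]^2$ is at most $CR^{-c}$. Almost surely, all the components of $\{\mathbf f\ge0\}$, $\{\mathbf f\le0\}$ and $\{\mathbf f=0\}$ are bounded.
\item For every $\ell>0$, almost surely $\{\mathbf f\ge-\ell\}$ has a unique unbounded component.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not address the convergence of the Gaussian crossing probabilities to Cardy's formula. Theorem \ref{t:rsw} shows that this convergence holds for one array satisfying Hypothesis \ref{H} if and only if it holds for all of them. We do not claim that the exponent $c$ or the moment condition is optimal.
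\end{remark}

\subsection{Known results}

We use the following Gaussian estimates.

\begin{proposition}\label{p:gauss}
\begin{enumerate}
\item In both models, for every $a\ge1$ there is $c>0$ such that, for all large $R$, each rectangle contained in $K$ with aspect ratio in $[1/a,a]$ is crossed by $\{g>0\}$ with probability at least $c$. For each fixed rectangle, the probability that $\{g=0\}$ crosses it is bounded below by a positive constant for all large $R$.
\item In the Bargmann--Fock model, for all $\ell>0$ and $a>0$ there is $c>0$ such that a path in $\{g\ge-\ell\}$ crosses $[0,a]\times[0,1]$ with probability at least $1-e^{-cR}$.
\end{enumerate}
\end{proposition}

For the Bargmann--Fock model, in which $g$ is stationary and isotropic, point (1) is the main theorem of \cite{BG} and point (2) is proved in \cite{RV}. Both are stated for rectangles in \cite[Section 1]{RV}.

For the Kostlan model, point (1) is the main theorem of \cite{BMW} read in the chart $x\mapsto(1,x)/\sqrt{1+|x|^2}$. That theorem concerns a subset of the sphere whose closure has no antipodal points, and the quads in it which are crossed by a bounded chain of spherical boxes of comparable sizes. It bounds from below the probability of a crossing by $\{g\ne0\}$ at all scales, and by $\{g=0\}$ at scales larger than a constant times $d^{-1/2}$. The chart is a diffeomorphism onto an open hemisphere, so the images of our rectangles are quads of this type. Finally, $g$ and $-g$ have the same law.

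For $z\in K_0$ and $0<r<r'\le1/2$, let $\Arm_z(r,r')$ be the set of $\psi\in C(K)$ such that a connected subset of $\{\psi\ge0\}\cap\{r\le|x-z|_\infty\le r'\}$ meets both boundary squares of this annulus. There is $c_0\in(0,1)$, depending only on $L$, such that for all large $R$
\begin{equation}\label{annulus}
\Pp\big(g\in\Arm_z(r,2r)\big)\le1-c_0,\qquad z\in K_0,\quad 0<r\le1/4 .
\end{equation}
Indeed, the annulus is the union of four rectangles of size $4r\times r$. If $\{g<0\}$ crosses each of them in the long direction, then $g\notin\Arm_z(r,2r)$. The covariance of $g$ is positive on the annulus. In the Kostlan model this is because it is a positive multiple of $(1+\langle x,y\rangle)^d$, and $\langle x,y\rangle\ge-|x-y|^2/4>-1$. By Pitt's inequality \cite{Pitt}, the four crossings are positively correlated, and \eqref{annulus} follows from Proposition \ref{p:gauss}.

We also use two classical topological facts.
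\begin{enumerate}
\item[(T1)] If $\mathcal C$ is a continuum and $W$ is a closed set which does not contain $\mathcal C$, then each component of $\mathcal C\cap W$ meets the closure of $\mathcal C\setminus W$. A continuum which meets both boundary curves of a closed annulus has a subcontinuum inside the annulus which meets both of them. See \cite[Chapter V]{Nad}.
\item[(T2)] If $A$ is a closed subset of a quad $\mathcal Q$, then exactly one of the following holds: $A$ crosses $\mathcal Q$, or a path in $\mathcal Q\setminus A$ joins the top side to the bottom side.
\end{enumerate}

\subsection{Conventions}

We fix $\kappa\in(0,1]$ and set
\begin{equation}\label{param}
\eta=\min\Big(1,\frac{-\log(1-c_0/2)}{\log10}\Big),\qquad \eps=\frac{\eta\kappa}{144},\qquad m=\lceil20/\eps\rceil,\qquad\lambda=\log R .
\end{equation}
In Sections \ref{s:approx} and \ref{s:rate} and in Appendix \ref{a:clt}, the constants $c,C>0$ depend only on $L,M,\kappa$, and $R$ is larger than a threshold depending only on $L,M,\kappa$.

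The Hellinger distance between two laws with densities $p$ and $q$ is defined by $H^2(p,q)=\int(\sqrt p-\sqrt q)^2$. It is at most $\sqrt2$ and it dominates the total variation distance. If $\gamma$ is a standard Gaussian law and $v$ is a vector, then
\begin{equation}\label{shift}
H^2\big(\gamma(\cdot-v),\gamma\big)=2-2e^{-|v|^2/8}\le|v|^2/4 .
\end{equation}

\section{Approximation by block sums}\label{s:approx}

\subsection{Estimates on the monomials}

For $i=1,2$ let $\mu_i(x)=R|x_i|$ in the Bargmann--Fock model, and $\mu_i(x)=R|x_i|/\sqrt{1+|x|^2}$ in the Kostlan model. Let $\mathfrak S$ be the group of the four maps $(x_1,x_2)\mapsto(\pm x_1,\pm x_2)$, and set
\[
d_*(x,y)=\min_{\iota\in\mathfrak S}|x-\iota y|_\infty=\max_i\big||x_i|-|y_i|\big|,\qquad
\Delta(\alpha,x)=\max_i\big|\sqrt{\alpha_i}-\mu_i(x)\big| .
\]
The map $x\mapsto x/\sqrt{1+|x|^2}$ is bi-Lipschitz on $K$. Hence in both models
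\begin{equation}\label{bilip}
cR\,d_*(x,y)\le|\mu(x)-\mu(y)|_\infty\le CR\,d_*(x,y),\qquad x,y\in K .
\end{equation}
Let $e_1,e_2$ be the canonical basis of $\N^2$. We have $|\varphi_{\alpha+e_i}(x)|=\rho_i(\alpha,x)|\varphi_\alpha(x)|$, where respectively in the two models
\[
\rho_i(\alpha,x)=\frac{R|x_i|}{\sqrt{\alpha_i+1}},\qquad
\rho_i(\alpha,x)=|x_i|\sqrt{\frac{d-|\alpha|}{\alpha_i+1}} .
\]

\begin{lemma}\label{l:mono}
Let $x\in K$.
\begin{enumerate}
\item We have $\sum_{\alpha\in I}\varphi_\alpha(x)^2=1$ and $|\varphi_\alpha(x)|\le e^{-\Delta(\alpha,x)^2/2}$.
\item If $\alpha\in\N^2$ and $\Delta(\alpha,x)\le3\lambda$, then $|\alpha|\le CR^2$, and $d-|\alpha|\ge cd$ in the Kostlan model. If moreover $\sqrt{\alpha_i}\ge R^\eps$, then $|\log\rho_i(\alpha,x)|\le C\lambda/\sqrt{\alpha_i}$.
\item If $\alpha_i\ge1$ and $\alpha+e_i\in I$, then $|\varphi_\alpha(x)|\le|\varphi_{\alpha-e_i}(x)|+|\varphi_{\alpha+e_i}(x)|$.
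\end{enumerate}
\end{lemma}

\begin{proof}
(1) The numbers $\varphi_\alpha(x)^2$ form the law of a random vector $(X_1,X_2)$, where $X_i$ is Poisson or binomial with mean $\mu_i^2$. In both cases $\E e^{tX_i}\le\exp(\mu_i^2(e^t-1))$ for all real $t$. Taking $e^t=\sqrt n/\mu_i$ and using $\log u\ge1-1/u$, we get
\[
\Pp(X_i=n)\le\exp\big(\mu_i\sqrt n-\mu_i^2-n\log(\sqrt n/\mu_i)\big)\le e^{-(\sqrt n-\mu_i)^2}.
\]
The cases $n=0$ and $\mu_i=0$ are immediate.

(2) We have $|\alpha_j-\mu_j^2|\le C\lambda R$ for $j=1,2$, which gives $|\alpha|\le CR^2$. If $\sqrt{\alpha_i}\ge R^\eps$, then $\mu_i/\sqrt{\alpha_i+1}=1+O(\lambda/\sqrt{\alpha_i})$. This settles the Bargmann--Fock model. In the Kostlan model let $\mu_0^2=d-\mu_1^2-\mu_2^2=d/(1+|x|^2)$, so that $\mu_0^2\ge cd$ and $d-|\alpha|=\mu_0^2(1+O(\lambda/R))$. It remains to note that $\sqrt{\alpha_i}\le R$ and
\[
\rho_i(\alpha,x)=\frac{\mu_i}{\sqrt{\alpha_i+1}}\cdot\frac{\sqrt{d-|\alpha|}}{\mu_0}.
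\]

(3) We have $\varphi_\alpha^2=\theta\,|\varphi_{\alpha-e_i}\varphi_{\alpha+e_i}|$, where $\theta^2=(\alpha_i+1)/\alpha_i$ in the first model and $\theta^2$ has the additional factor $(d-|\alpha|+1)/(d-|\alpha|)$ in the second. Thus $\theta\le2$, and the claim follows.
\end{proof}

\subsection{Blocks of indices}

Define $n_0=0$ and $n_{j+1}=n_j+\max(1,\lfloor R^{-\eps}\sqrt{n_j}\rfloor)$. A \emph{segment} is the set of even integers, or the set of odd integers, in an interval $[n_j,n_{j+1})$, provided that this set is nonempty. For a segment $J$ and $n\in J$, the definition gives
\begin{equation}\label{segment}
\operatorname{diam}J\le R^{-\eps}\sqrt n,\qquad |J|\ge cR^{-\eps}\sqrt{1+n},\qquad\text{and}\qquad\sqrt n\ge R^\eps\ \text{ if }|J|>1 .
\end{equation}
In particular the square roots of two elements of $J$ differ by at most $1$.

A \emph{block} is a product $B=J_1\times J_2$ of two segments. The blocks form a partition of $\N^2$, and we write $B(\alpha)$ for the block containing $\alpha$. Let $\beta=(\min J_1,\min J_2)$ be the corner of $B$. We define the continuous cut-off function
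\[
\chi_B(x)=\min\Big(1,\big(2-\Delta(\beta,x)/\lambda\big)_+\Big),\qquad x\in K .
\]
For every $\alpha\in\N^2$ in the convex hull of $B$,
\begin{equation}\label{cutoff}
\chi_B(x)>0\ \Longrightarrow\ \Delta(\alpha,x)\le3\lambda,\qquad\qquad\chi_B(x)<1\ \Longrightarrow\ \Delta(\alpha,x)\ge\lambda-1 .
\end{equation}
Moreover, if $\chi_B(x)>0$ and $\chi_B(x')>0$, then $|\mu(x)-\mu(x')|_\infty\le4\lambda$, so that by \eqref{bilip}
\begin{equation}\label{range}
d_*(x,x')\le C\lambda/R .
\end{equation}

Let $\mathcal B$ be the set of blocks for which $\chi_B$ is not identically zero on $K$, and let $\Lambda$ be their union. By Lemma \ref{l:mono}, $\Lambda\subset I\cap[0,CR^2]^2$. Hence $|\mathcal B|\le CR^4$, and $|B|\le CR^2$ for $B\in\mathcal B$. With the weights
\[
\sigma_\alpha=\big((1+\alpha_1)(1+\alpha_2)\big)^{-1/2},
\]
inequality \eqref{segment} yields
\begin{equation}\label{size}
\frac1{|B(\alpha)|}\le CR^{2\eps}\sigma_\alpha,\qquad\qquad
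\sum_{B\in\mathcal B}\frac1{|B|}=\sum_{\alpha\in\Lambda}\frac1{|B(\alpha)|^2}\le CR^{4\eps}\lambda^2 .
\end{equation}

For an array $a$ we write $a_B=(a_\alpha)_{\alpha\in B}\in\R^B$, and similarly $\varphi_B(x)=(\varphi_\alpha(x))_{\alpha\in B}$. The next lemma shows that the vectors $\varphi_B(x)$ almost lie in a space of bounded dimension.

\begin{lemma}\label{l:space}
For each $B\in\mathcal B$ there is a subspace $V_B\subset\R^B$ with $1\le\dim V_B\le(m+1)^2$, whose orthogonal projection is denoted by $\Pi_B$, such that:
\begin{enumerate}
\item $|v|_\infty\le C|B|^{-1/2}|v|$ for all $v\in V_B$;
\item $|\varphi_B(x)-\Pi_B\varphi_B(x)|\le R^{-18}$ for all $x\in K$ with $\chi_B(x)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\{\chi_B>0\}$ is nonempty and open in $K$, so it contains a point $y$ with $y_1y_2\ne0$. For $\alpha\in B$ let $\omega_\alpha=\varphi_\alpha(y)/\varphi_\beta(y)$. This number is positive since $\alpha-\beta$ has even coordinates. One goes from $\beta$ to $\alpha$ with at most $R^{-\eps}\sqrt{\beta_i}$ unit steps in the direction $e_i$, and with no such step if $|J_i|=1$. By \eqref{segment}, \eqref{cutoff} and Lemma \ref{l:mono}(2) we obtain $|\log\omega_\alpha|\le C\lambda R^{-\eps}$, so that $1/2\le\omega_\alpha\le2$. We define
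\[
V_B=\big\{(\omega_\alpha P(\alpha))_{\alpha\in B}:\ P\text{ is a real polynomial of degree at most $m$ in each variable}\big\}.
\]

(1) If $J$ is a finite arithmetic progression and $P$ is a polynomial in one variable of degree at most $m$, then
\[
\max_JP^2\le\frac{C_m}{|J|}\sum_JP^2 .
\]
This is trivial when $|J|$ is bounded in terms of $m$. For larger $|J|$, map the convex hull of $J$ affinely onto $[0,1]$. The mean of $P^2$ over $J$ is then a Riemann sum, which is at least $\frac12\int_0^1P^2$, and all norms are equivalent on the polynomials of degree at most $m$. Applying this inequality in each variable proves (1).

(2) If $\chi_B(x)>0$ and $\alpha\in B$, then
\[
\varphi_\alpha(x)=\varphi_\beta(x)\,\omega_\alpha\exp\Big(\sum_{i:\,|J_i|>1}(\alpha_i-\beta_i)\log\frac{|x_i|}{|y_i|}\Big).
\]
For the indices $i$ in this sum, $|x_i|/|y_i|=\rho_i(\beta,x)/\rho_i(\beta,y)$. By Lemma \ref{l:mono}(2) and \eqref{segment}, the exponent is thus $O(\lambda R^{-\eps})$. Replace the exponential by its Taylor polynomial of degree $m$. Since $|\varphi_\beta(x)|\le1$, this gives an element of $V_B$ whose distance to $\varphi_B(x)$ is at most $|B|^{1/2}(C\lambda R^{-\eps})^{m+1}\le R^{-18}$.
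\end{proof}

Let $\mathcal V=\prod_{B\in\mathcal B}V_B$, and let $\Pi a=(\Pi_Ba_B)_{B\in\mathcal B}\in\mathcal V$. To each $w\in\mathcal V$ we associate the continuous function
\[
F_w(x)=\sum_{B\in\mathcal B}\chi_B(x)\,\langle w_B,\varphi_B(x)\rangle,\qquad x\in K .
\]

\begin{lemma}\label{l:approx}
For every array $a$ with $\|a\|_*<\infty$ we have $\sup_K|f_a-F_{\Pi a}|\le R^{-10}\|a\|_*$.
\end{lemma}

\begin{proof}
We write
\[
f_a-F_{\Pi a}=\sum_{\alpha\in I}(1-\chi_{B(\alpha)})\,a_\alpha\varphi_\alpha+\sum_{B\in\mathcal B}\chi_B\,\langle a_B,\varphi_B-\Pi_B\varphi_B\rangle .
\]
Suppose that $\chi_{B(\alpha)}(x)<1$. Then $t=\Delta(\alpha,x)\ge\lambda-1$ and $|\alpha|\le C(R+t)^2$, so Lemma \ref{l:mono}(1) gives
\begin{equation}\label{far}
(1+|\alpha|)^3|\varphi_\alpha(x)|\le C(R+t)^6e^{-t^2/2}\le R^{-11}.
\end{equation}
The first sum is therefore at most $R^{-11}\|a\|_*$ in absolute value. By Lemma \ref{l:space}(2), the second one is at most $R^{-18}\sum_{\alpha\in\Lambda}|a_\alpha|\le CR^{-12}\|a\|_*$.
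\end{proof}

\subsection{Two enclosing fields}

We first construct a shift of the coefficients which has small norm and raises the field everywhere. Let $\Lambda'$ be the set of $\alpha'\in I$ with two even coordinates such that $|\alpha'-\alpha|_\infty\le1$ for some $\alpha\in\Lambda$. Define the array $h_\alpha=\sigma_\alpha\one_{\Lambda'}(\alpha)$.

\begin{lemma}\label{l:h}
We have $|h|^2\le C\lambda^2$ and $\|h\|_*\le C$. For all $x\in K$,
\[
\sum_{\alpha\in\Lambda}\sigma_\alpha|\varphi_\alpha(x)|\le Cf_h(x)\qquad\text{and}\qquad f_h(x)\ge cR^{-2}.
\]
\end{lemma}

\begin{proof}
The bounds on the norms follow from $\Lambda'\subset[0,CR^2]^2$ and $\sigma_\alpha\le1$. The functions $\varphi_{\alpha'}$ with $\alpha'\in\Lambda'$ are nonnegative. Let $\alpha\in\Lambda$, and apply Lemma \ref{l:mono}(3) to each odd coordinate of $\alpha$. This is allowed in the Kostlan model because $d-|\alpha|\ge cd$. We find that $|\varphi_\alpha|$ is at most the sum of the $\varphi_{\alpha'}$ over the $\alpha'\in\Lambda'$ with $|\alpha'-\alpha|_\infty\le1$. For these indices $\sigma_\alpha\le2\sigma_{\alpha'}$, and each $\alpha'$ is used at most nine times. This proves the first inequality.

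By \eqref{far}, $\sum_{\alpha\notin\Lambda}\varphi_\alpha(x)^2\le1/2$. Hence $\sum_{\alpha\in\Lambda}|\varphi_\alpha(x)|\ge\sum_{\alpha\in\Lambda}\varphi_\alpha(x)^2\ge1/2$. As $\sigma_\alpha\ge cR^{-2}$ on $\Lambda$, the second inequality follows from the first.
\end{proof}

Let $\gamma_B$ be the standard Gaussian law on $V_B$. Let $(Z_B)_{B\in\mathcal B}$ be independent vectors with laws $\gamma_B$, independent of $\xi$. We define an array $\zeta$ by $\zeta_B=\lambda|B|^{-1/2}Z_B$ for $B\in\mathcal B$ and $\zeta_\alpha=0$ for $\alpha\notin\Lambda$. Finally we set
\[
\xi^\pm=\xi+\zeta\pm R^{4\eps}h,\qquad F^\pm=F_{\Pi\xi^\pm}.
\]
The role of $\zeta$ is to give a density to the block sums.

\begin{proposition}\label{p:sandwich}
With probability at least $1-C/R$, we have $F^-\le f\le F^+$ on $K$. Moreover, for each choice of the sign, the vectors $\Pi_B\xi_B^\pm$, $B\in\mathcal B$, are independent, and their laws $\nu_B^\pm$ have densities on $V_B$ and satisfy
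\begin{equation}\label{budget}
\sum_{B\in\mathcal B}H^2(\nu_B^\pm,\gamma_B)\le R^{9\eps}.
\end{equation}
\end{proposition}

\begin{proof}
Consider the event on which $\|\xi\|_*\le R$ and $|Z_B|\le\lambda$ for all $B\in\mathcal B$. Its complement has probability at most $C/R+CR^4e^{-\lambda^2/4}\le C/R$. On this event, Lemma \ref{l:space}(1) and \eqref{size} give
\[
|\zeta_\alpha|\le\frac{C\lambda^2}{|B(\alpha)|}\le R^{3\eps}\sigma_\alpha,\qquad\alpha\in\Lambda .
\]
By Lemma \ref{l:h} we deduce that $|f_\zeta|\le\frac12R^{4\eps}f_h$ on $K$, and then that
\[
f_{\xi^+}-f\ge R^{-2},\qquad f-f_{\xi^-}\ge R^{-2}\qquad\text{on }K .
\]
Since $\|\xi^\pm\|_*\le2R$, Lemma \ref{l:approx} gives $|f_{\xi^\pm}-F^\pm|\le2R^{-9}$. This proves the first assertion.

The vectors $\Pi_B\xi_B^\pm=\Pi_B\xi_B+\zeta_B\pm R^{4\eps}\Pi_Bh_B$ are independent because the blocks are disjoint. By Lemma \ref{l:clt} in Appendix \ref{a:clt}, the triangle inequality and \eqref{shift},
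\[
H^2(\nu_B^\pm,\gamma_B)\le\frac{2R^\eps}{|B|}+\frac12R^{8\eps}|h_B|^2 .
\]
By \eqref{size} and Lemma \ref{l:h}, the sum over $B$ is at most $CR^{8\eps}\lambda^2\le R^{9\eps}$.
\end{proof}

\section{Rate of convergence of the connection probabilities}\label{s:rate}

Let $\Gamma=\Pi G$. Its components $\Gamma_B$ are independent with laws $\gamma_B$. Fix connection events $E_1,\dots,E_k$ of span at least $R^{\kappa-1}$, and write $X(\psi)=(\one_{E_j}(\psi))_{j\le k}$. We use the decomposition
\begin{equation}\label{split}
\TV\big(X(f),X(g)\big)\le I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
I_1&=\TV\big(X(f),X(F^+)\big),\\
I_2&=\max_\pm\ \TV\big(X(F^\pm),X(F_\Gamma)\big),\\
I_3&=\TV\big(X(F_\Gamma),X(g)\big).
\end{align*}
The main term is $I_2$. Its estimation requires an arm estimate for the Gaussian field $F_\Gamma$ only.

\subsection{An arm estimate}

\begin{lemma}\label{l:arm}
For $z\in K_0$ and $\lambda^2/R\le r<r'\le1/2$, we have
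\[
\Pp\big(F_\Gamma\in\Arm_z(r,r')\big)\le C(r/r')^\eta .
\]
The same bound holds for $-F_\Gamma$.
\end{lemma}

\begin{proof}
If $\|G\|_*\le R$, then Lemmas \ref{l:approx} and \ref{l:h} give $F_\Gamma\le g+R^{-9}\le f_{G+R^{-6}h}$ on $K$. By \eqref{shift}, the total variation distance between $G$ and $G+R^{-6}h$ is at most $C\lambda R^{-6}$. Since arm events are increasing, \eqref{annulus} implies
\begin{equation}\label{annulusF}
\Pp\big(F_\Gamma\in\Arm_z(t,2t)\big)\le1-c_0/2,\qquad0<t\le1/4 .
\end{equation}

Let $r_j=10^jr$ for the integers $j\ge0$ such that $2r_j\le r'$, and let $A_j=\{r_j\le|x-z|_\infty\le2r_j\}$. We say that $j$ is good if none of the numbers $|\iota z-z|_\infty$, $\iota\in\mathfrak S$, belongs to $[r_j/2,4r_j]$. These intervals are disjoint, so at most three indices are not good. If $j$ is good and $x\in A_j$, the triangle inequality gives
\[
r_j/2\le d_*(x,z)\le2r_j .
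\]
Consequently, if $i<j$ are good, $x\in A_i$ and $x'\in A_j$, then $d_*(x,x')\ge r_j/2-2r_i\ge3\lambda^2/R$. By \eqref{range}, no function $\chi_B$ is positive at both $x$ and $x'$. The restrictions of $F_\Gamma$ to the good annuli thus depend on disjoint sets of blocks, and they are independent.

By (T1), the event $\Arm_z(r,r')$ is contained in each $\Arm_z(r_j,2r_j)$. There are at least $\log_{10}(r'/r)-4$ good indices, so the claim follows from \eqref{annulusF} and \eqref{param}. Finally, $-F_\Gamma$ has the same law as $F_\Gamma$.
\end{proof}

\subsection{Estimation of $I_2$}

\begin{lemma}\label{l:I2}
We have $I_2\le CR^{-\eta\kappa/32}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the exploration.} Cut $K_0$ into $\lceil2LR\rceil^2$ equal closed squares, called cells. Their side lies between $1/(2R)$ and $1/R$. Let $N_0=\lfloor R^\kappa\rfloor$ and $u\in\{0,\dots,N_0-1\}$. The \emph{grid} is the union of the cells whose row index or column index is congruent to $u$ modulo $N_0$. Every connected subset of $K_0$ with diameter at least $R^{\kappa-1}$ for $|\cdot|_\infty$ meets the grid.

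Let $w\in\mathcal V$. To \emph{open} a cell means to reveal the coordinates $w_B$ such that $\chi_B$ is not identically zero on the cell. This determines $F_w$ on the cell. We begin by opening all the cells of the grid. At each later stage let $W$ be the union of the opened cells. A \emph{known cluster} is a component of $W\cap\{F_w\ge0\}$ or of $W\cap\{F_w\le0\}$ which meets the grid. If some unopened cell meets a known cluster, we open the first such cell in a fixed order. Otherwise we stop. Each decision is a measurable function of the coordinates already revealed.

\medskip
\textbf{Step 2: the exploration determines $X(F_w)$.} Let $W$ be the final union of opened cells. Let $s=\pm1$, and let $\mathcal C$ be a component of $K_0\cap\{sF_w\ge0\}$ which meets the grid. We claim that $\mathcal C\subset W$. If not, consider a component of $\mathcal C\cap W$ which meets the grid. By (T1) it meets the closure of $\mathcal C\setminus W$, and hence an unopened cell. But it is contained in a known cluster, which contradicts the stopping rule.

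Let $E_j$ be associated with $D,S,T,s,\ell$. A connected subset of $D\cap\{sF_w\ge\ell\}$ which meets $S$ and $T$ has diameter at least $R^{\kappa-1}$, so it meets the grid. As $\ell\ge0$, it is contained in $W$ by the claim. Thus $F_w\in E_j$ if and only if a component of $D\cap W\cap\{sF_w\ge\ell\}$ meets $S$ and $T$. This condition involves only the revealed coordinates.

\medskip
\textbf{Step 3: the revealment.} Let $\delta_B(u)$ be the probability that the coordinate $B$ is revealed when $w=\Gamma$. Let $U$ be uniform on $\{0,\dots,N_0-1\}$ and independent of $\Gamma$. We show that
\begin{equation}\label{reveal}
\E\,\delta_B(U)\le CR^{-\eta\kappa/4}.
\end{equation}
If $\chi_B$ vanishes on $K_0$, then $B$ is never revealed. Otherwise choose $z\in K_0$ with $\chi_B(z)>0$, and set $r=R^{\kappa/4-1}$ and $r'=R^{\kappa/2-1}$. By \eqref{range}, if $B$ is revealed, then for some $\iota\in\mathfrak S$ an opened cell is contained in $\{|x-\iota z|_\infty\le r\}$.

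For each $\iota$, at most $CR^{\kappa/2}$ rows and columns meet the square $\{|x-\iota z|_\infty\le r'\}$. The grid therefore meets this square with probability at most $CR^{-\kappa/2}$. If it does not, the opened cell is not in the grid. It then meets a connected subset of $\{F_\Gamma\ge0\}$ or of $\{F_\Gamma\le0\}$ which reaches the grid. By (T1), one of the functions $\pm F_\Gamma$ belongs to $\Arm_{\iota z}(r,r')$. Lemma \ref{l:arm} bounds the probability of this event by $CR^{-\eta\kappa/4}$, and \eqref{reveal} follows.

\medskip
\textbf{Step 4: conclusion.} For each $u$ we apply Lemma \ref{l:explo} of Appendix \ref{a:explo} to the product measures $\bigotimes_B\gamma_B$ and $\bigotimes_B\nu_B^\pm$. By Step 2,
\[
\TV\big(X(F^\pm),X(F_\Gamma)\big)^2\le\sum_{B\in\mathcal B}H^2(\nu_B^\pm,\gamma_B)\sqrt{\delta_B(u)} .
\]
The left-hand side does not depend on $u$. We average over $u$ and use Jensen's inequality, \eqref{reveal} and \eqref{budget}. This gives $I_2^2\le CR^{9\eps-\eta\kappa/8}=CR^{-\eta\kappa/16}$.
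\end{proof}

\subsection{Estimation of $I_1$ and $I_3$}

\begin{lemma}\label{l:I1}
We have $I_1+I_3\le CkR^{-\eta\kappa/32}$.
\end{lemma}

\begin{proof}
Let $\Omega_0$ be the event $\{F^-\le f\le F^+\text{ on }K\}$, and let $Y_j=\one_{E_j}(F^+)-\one_{E_j}(F^-)$. Since $E_j$ is monotone, $Y_j$ has a fixed sign on $\Omega_0$, and on this event $\one_{E_j}(f)\ne\one_{E_j}(F^+)$ implies $Y_j\ne0$. Therefore
\[
\Pp\big(\one_{E_j}(f)\ne\one_{E_j}(F^+)\big)\le\Pp(\Omega_0^c)+\big|\E(Y_j\one_{\Omega_0})\big|\le2\Pp(\Omega_0^c)+|\E Y_j|\le\frac CR+2I_2,
\]
where we used Proposition \ref{p:sandwich}. Summing over $j$ and using Lemma \ref{l:I2}, we obtain the bound on $I_1$. In particular
\begin{equation}\label{toF}
\TV\big(X(f),X(F_\Gamma)\big)\le I_1+I_2\le CkR^{-\eta\kappa/32}.
\end{equation}
The law of $F_\Gamma$ does not depend on the law of $\xi$, and the Gaussian array satisfies Hypothesis \ref{H}. Inequality \eqref{toF} for this array is the bound on $I_3$.
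\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

By \eqref{split} and Lemmas \ref{l:I2} and \ref{l:I1}, the theorem holds with $c=\eta/32$ when $R$ exceeds a threshold depending only on $L,M,\kappa$. The constant $\eta$ was defined in \eqref{param} and depends only on $L$. The remaining values of $R$ are covered by increasing $C$. \qed

\section{Proof of Theorems \ref{t:rsw} and \ref{t:phase}}\label{s:cor}

\subsection{Proof of Theorem \ref{t:rsw}}

Choose $L$ with $\mathcal Q\subset K_0$, and let $\psi\in C(K)$. By (T2), the set $\{\psi>0\}$ crosses $\mathcal Q$ if and only if no component of $\mathcal Q\cap\{\psi\le0\}$ joins the top side to the bottom side. This is the complement of a connection event, and the same holds for $\{\psi<0\}$.

Next, $\{\psi=0\}$ crosses $\mathcal Q$ if and only if both $\{\psi\ge0\}$ and $\{\psi\le0\}$ cross $\mathcal Q$. One implication is obvious. For the other, suppose that $\{\psi=0\}$ does not cross $\mathcal Q$. By (T2), there is a path from the top to the bottom on which $\psi$ does not vanish. The sign of $\psi$ is constant on this path, which prevents one of the two crossings.

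The opposite sides of $\mathcal Q$ are at a positive distance, so all these connection events have span at least $R^{-1/2}$ for large $R$. The first assertion now follows from Theorem \ref{t:main} with $\kappa=1/2$ and $k\le2$.

If $\mathcal Q$ is a rectangle, the lower bounds follow from the first assertion and Proposition \ref{p:gauss}(1). They hold in both directions of $\mathcal Q$. A vertical crossing by $\{f<0\}$ excludes a horizontal crossing by $\{f>0\}$ or by $\{f=0\}$, and a vertical crossing by $\{f>0\}$ excludes a horizontal crossing by $\{f<0\}$. This gives the upper bounds. \qed

\subsection{Proof of Theorem \ref{t:phase}}

Recall that $f(x)=\mathbf f(Rx)$. We take $L=4$ and $\kappa=1/2$, and we may assume that $R$ is large.

(1) Consider the connection events with $D=[-1,1]^2$, $S=[-R^{-1/2},R^{-1/2}]^2$, $T=\partial D$, $\ell=0$ and $s=\pm1$. By (T1), they contain the events in the statement. By Lemma \ref{l:arm} with $z=0$, $r=R^{-1/2}$ and $r'=1/2$, their probability for $F_\Gamma$ is at most $CR^{-\eta/2}$. Inequality \eqref{toF} gives the required bound for $f$. An unbounded component would realize one of these events for all large integers $R$, which has probability zero.

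(2) For $R=2^j$, consider the four rectangles of size $4R\times R$ whose union is the annulus $\{R\le|x|_\infty\le2R\}$, and the rectangle $[R,4R]\times[0,R]$. By Proposition \ref{p:gauss}(2) at level $\ell/2$, together with stationarity and isotropy, the set $\{\mathbf g\le-\ell\}$ crosses one of them in the short direction with probability at most $Ce^{-cR}$. After rescaling, these crossings are connection events with $s=-1$ and span $1$. By Theorem \ref{t:main}, the corresponding probability for $\mathbf f$ is at most $C2^{-cj}$.

By the Borel--Cantelli lemma and (T2), almost surely for all large $j$, each of the five rectangles is crossed in the long direction by a path in $\{\mathbf f>-\ell\}$. The first four paths contain a circuit around $(-2^j,2^j)^2$. The fifth path joins the circuit of index $j$ to the circuit of index $j+1$. All these circuits thus lie in one unbounded component of $\{\mathbf f\ge-\ell\}$. Any unbounded component meets one of the circuits, which proves uniqueness. \qed

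\appendix

\section{A central limit theorem in Hellinger distance}\label{a:clt}

The following lemma is a consequence of a one-term Edgeworth expansion, see \cite{BR}. The rate $1/N$ under a fourth moment is familiar from the entropic central limit theorem \cite{BCG}. We give a proof because our summands may be discrete and have different laws.

\begin{lemma}\label{l:clt}
Let $B\in\mathcal B$ and $N=|B|$. The law of $\Pi_B\xi_B+\lambda N^{-1/2}Z_B$ has a density $p$ on $V_B$, and $H^2(p,\gamma_B)\le R^\eps/N$.
\end{lemma}

\begin{proof}
Write $\gamma$ for the density of $\gamma_B$, and set $n=\dim V_B$ and $\tau=\lambda N^{-1/2}$. The density $p$ exists since $\tau>0$. As $H^2\le2$, we may assume that $N>R^\eps/2$, and then $\tau\le1$. Recall also that $N\le CR^2$.

For $t\in V_B$ we have $\langle t,\Pi_B\xi_B\rangle=\sum_{\alpha\in B}t_\alpha\xi_\alpha$, and $|t|_\infty\le C|t|/\sqrt N$ by Lemma \ref{l:space}(1). Let $c_1>0$ be a small constant and suppose that $|t|\le c_1\sqrt N$. Expanding the logarithm of the characteristic function of each $\xi_\alpha$ to the third order, we obtain $\widehat p(t)=\exp(-|t|^2/2+v(t))$, where
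\[
v(t)=-\mathrm iP(t)-\frac{\tau^2|t|^2}2+O\Big(\frac{|t|^4}N\Big),\qquad P(t)=\frac16\sum_{\alpha\in B}\E(\xi_\alpha^3)\,t_\alpha^3=O\Big(\frac{|t|^3}{\sqrt N}\Big).
\]
If $c_1$ is small enough, then $\operatorname{Re}v(t)\le|t|^2/4$. The inequality $|e^v-1-v|\le|v|^2e^{(\operatorname{Re}v)_+}$ gives
\[
\big|\widehat p(t)-e^{-|t|^2/2}(1-\mathrm iP(t))\big|\le\frac{C\lambda^2}N(1+|t|)^8e^{-|t|^2/4},\qquad|t|\le c_1\sqrt N .
\]
On the region $|t|>c_1\sqrt N$ we use $|\widehat p(t)|\le e^{-\tau^2|t|^2/2}$. The integral of $|\widehat p|$ over this region is at most $C\tau^{-n}e^{-c_1^2\lambda^2/4}\le C/N$. The integral of $e^{-|t|^2/2}|1-\mathrm iP(t)|$ over it is also at most $C/N$.

The function $-\mathrm iP(t)e^{-|t|^2/2}$ is the Fourier transform of $\gamma\Psi$, where $\Psi$ is a linear combination of Hermite polynomials of degree three with real coefficients of order $N^{-1/2}$. In particular $\Psi$ is odd and $\int\gamma\Psi^2\le C/N$. By Fourier inversion,
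\begin{equation}\label{edge}
\sup_{V_B}|p-\gamma(1+\Psi)|\le C\lambda^2/N .
\end{equation}

For $a,b\ge0$ and $y\in\R$ we have $(\sqrt a-\sqrt b)^2\le|a-b|$ and $|\sqrt{(1+y)_+}-1|\le|y|$. Comparing $\sqrt p$ and $\sqrt\gamma$ with $\sqrt{\gamma(1+\Psi)_+}$, we get
\[
(\sqrt p-\sqrt\gamma)^2\le2|p-\gamma(1+\Psi)|+2\gamma\Psi^2 .
\]
By \eqref{edge}, the ball $\mathcal O=\{y\in V_B:|y|\le\lambda\}$ contributes at most $C\lambda^{n+2}/N$ to $H^2(p,\gamma)$. Since $\Psi$ is odd, \eqref{edge} also gives $|\int_{\mathcal O}(p-\gamma)|\le C\lambda^{n+2}/N$. The complement of $\mathcal O$ therefore contributes at most
\[
\int_{\mathcal O^c}(p+\gamma)\le2\int_{\mathcal O^c}\gamma+\frac{C\lambda^{n+2}}N\le Ce^{-\lambda^2/4}+\frac{C\lambda^{n+2}}N .
\]
As $n\le(m+1)^2$ and $N\le CR^2$, the total is at most $R^\eps/N$ for large $R$.
\end{proof}

\section{Hellinger distance along an exploration}\label{a:explo}

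Let $\mathbf P=\bigotimes_{B\in\mathcal B}\mathbf P_B$ and $\mathbf Q=\bigotimes_{B\in\mathcal B}\mathbf Q_B$ be probability measures on a finite product of Euclidean spaces. We assume that $\mathbf P_B$ and $\mathbf Q_B$ have densities $p_B>0$ and $q_B$. An \emph{exploration} reveals the coordinates of a point $w$ one at a time. The choice of the next coordinate and the decision to stop are measurable functions of the values already revealed. Let $\mathcal R$ be the set of revealed coordinates. The next inequality is a Hellinger version of the entropic bound of \cite{DM}. It involves the revealment under $\mathbf P$ only.

\begin{lemma}\label{l:explo}
If the event $A$ is determined by the revealed coordinates and their values, then
\[
|\mathbf P(A)-\mathbf Q(A)|^2\le\sum_{B\in\mathcal B}H^2(p_B,q_B)\sqrt{\mathbf P(B\in\mathcal R)} .
\]
\end{lemma}

\begin{proof}
Let $\nu=|\mathcal R|$. After the exploration stops, reveal the remaining coordinates in a fixed order. This gives an ordering $B_1,\dots,B_n$ of $\mathcal B$. Let $\mathcal F_j$ be generated by the first $j$ revealed values. Then $B_j$ and the event $\{j\le\nu\}$ are $\mathcal F_{j-1}$-measurable, and $A\in\mathcal F_\nu$. Under $\mathbf P$, given $\mathcal F_{j-1}$, the vector $w_{B_j}$ has law $\mathbf P_{B_j}$. All expectations below are taken under $\mathbf P$. Set
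\[
\mathcal L_0=1,\qquad\mathcal L_j=\prod_{i\le j}\sqrt{\frac{q_{B_i}(w_{B_i})}{p_{B_i}(w_{B_i})}} .
\]
The process $(\mathcal L_j^2)$ is a martingale whose last value is $d\mathbf Q/d\mathbf P$. Hence $\mathcal L_j^2$ is the density of $\mathbf Q$ on $\mathcal F_j$, and $\mathcal L_\nu^2$ is its density on $\mathcal F_\nu$. By the Cauchy--Schwarz inequality and $\E\mathcal L_\nu^2=1$,
\[
|\mathbf P(A)-\mathbf Q(A)|^2\le\Big(\frac12\E|\mathcal L_\nu^2-1|\Big)^2\le\E(\mathcal L_\nu-1)^2=2(1-\E\mathcal L_\nu).
\]
On the other hand, $2\,\E(\mathcal L_{j-1}-\mathcal L_j\mid\mathcal F_{j-1})=\mathcal L_{j-1}H^2(p_{B_j},q_{B_j})$. With $A_{j,B}=\{j\le\nu,\ B_j=B\}\in\mathcal F_{j-1}$, this yields
\[
2(1-\E\mathcal L_\nu)=\sum_{B\in\mathcal B}H^2(p_B,q_B)\sum_{j=1}^n\E(\mathcal L_{j-1}\one_{A_{j,B}}).
\]
For fixed $B$, the events $A_{j,B}$ are disjoint and their union is $\{B\in\mathcal R\}$. Two applications of the Cauchy--Schwarz inequality give
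\[
\sum_{j=1}^n\E(\mathcal L_{j-1}\one_{A_{j,B}})\le\sum_{j=1}^n\sqrt{\mathbf P(A_{j,B})\,\mathbf Q(A_{j,B})}\le\sqrt{\mathbf P(B\in\mathcal R)\,\mathbf Q(B\in\mathcal R)} .
\]
Bounding $\mathbf Q(B\in\mathcal R)$ by $1$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale} {\sc K.~S. Alexander}, {\em Boundedness of level lines for two-dimensional random fields}, Ann. Probab., 24 (1996), pp.~1653--1674.

\bibitem{BG} {\sc V.~Beffara and D.~Gayet}, {\em Percolation of random nodal lines}, Publ. Math. Inst. Hautes \'Etudes Sci., 126 (2017), pp.~131--176.

\bibitem{Bel} {\sc D.~Beliaev}, {\em Smooth Gaussian fields and percolation}, Probab. Surv., 20 (2023), pp.~897--937.

\bibitem{BMW} {\sc D.~Beliaev, S.~Muirhead, and I.~Wigman}, {\em Russo--Seymour--Welsh estimates for the Kostlan ensemble of random polynomials}, Ann. Inst. Henri Poincar\'e Probab. Stat., 57 (2021). arXiv:1709.08961.

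\bibitem{BKS} {\sc I.~Benjamini, G.~Kalai, and O.~Schramm}, {\em Noise sensitivity of Boolean functions and applications to percolation}, Publ. Math. Inst. Hautes \'Etudes Sci., 90 (1999), pp.~5--43.

\bibitem{BR} {\sc R.~N. Bhattacharya and R.~Ranga~Rao}, {\em Normal approximation and asymptotic expansions}, Wiley, New York, 1976.

\bibitem{BCG} {\sc S.~G. Bobkov, G.~P. Chistyakov, and F.~G\"otze}, {\em Rate of convergence and Edgeworth-type expansion in the entropic central limit theorem}, Ann. Probab., 41 (2013), pp.~2479--2512.

\bibitem{BS} {\sc E.~Bogomolny and C.~Schmit}, {\em Percolation model for nodal domains of chaotic wave functions}, Phys. Rev. Lett., 88 (2002), 114102.

\bibitem{DM} {\sc V.~Dewan and S.~Muirhead}, {\em Upper bounds on the one-arm exponent for dependent percolation models}, Probab. Theory Related Fields, 185 (2023). arXiv:2102.12123.

\bibitem{FK} {\sc H.~Flasche and Z.~Kabluchko}, {\em Real zeroes of random analytic functions associated with geometries of constant curvature}, J. Theoret. Probab., 33 (2020), pp.~103--133.

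\bibitem{GV} {\sc C.~Garban and H.~Vanneuville}, {\em Bargmann--Fock percolation is noise sensitive}, Electron. J. Probab., 25 (2020). arXiv:1906.02666.

\bibitem{LM1} {\sc R.~Lachi\`eze-Rey and S.~Muirhead}, {\em Percolation of the excursion sets of planar symmetric shot noise fields}, Stochastic Process. Appl., 147 (2022). arXiv:1910.14504.

\bibitem{LM2} {\sc R.~Lachi\`eze-Rey and S.~Muirhead}, {\em Asymptotics for the critical level and a strong invariance principle for high intensity shot noise fields}, arXiv:2111.09180.

\bibitem{MV} {\sc S.~Muirhead and H.~Vanneuville}, {\em The sharp phase transition for level set percolation of smooth planar Gaussian fields}, Ann. Inst. Henri Poincar\'e Probab. Stat., 56 (2020), pp.~1358--1390.

\bibitem{Nad} {\sc S.~B. Nadler, Jr.}, {\em Continuum theory: an introduction}, Marcel Dekker, New York, 1992.

\bibitem{Pitt} {\sc L.~D. Pitt}, {\em Positively correlated normal variables are associated}, Ann. Probab., 10 (1982), pp.~496--499.

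\bibitem{RV} {\sc A.~Rivera and H.~Vanneuville}, {\em The critical threshold for Bargmann--Fock percolation}, Ann. H. Lebesgue, 3 (2020), pp.~169--215.

\bibitem{SS} {\sc O.~Schramm and J.~E. Steif}, {\em Quantitative noise sensitivity and exceptional times for percolation}, Ann. of Math. (2), 171 (2010), pp.~619--672.

\bibitem{TV} {\sc T.~Tao and V.~Vu}, {\em Local universality of zeroes of random polynomials}, Int. Math. Res. Not. IMRN, (2015), pp.~5053--5139.

\end{thebibliography}

\end{document}
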